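\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Crit}{\mathbf{Crit}}
\newcommand{\weakc}{\stackrel{\mathrm{d}}{\longrightarrow}}
\newcommand{\erdos}{Erd\H{o}s--R\'enyi}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
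\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Long-range percolation up to the critical dimension]{\erdos\ limits up to the critical dimension: long-range percolation on the hierarchical lattice and the discrete torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study percolation with kernel $J(x)\asymp\|x\|^{-\alpha}$ on a ball of the $d$-dimensional hierarchical lattice, or on the $d$-dimensional discrete torus, with $V$ vertices.
(i) For both models and every $0<\alpha<4d/3$, we locate the critical window and show that the maximal components, as metric measure spaces, have the \erdos\ scaling limit. Chatterjee, Maniyar and Sen proved this for $\alpha<5d/6$.
(ii) On the hierarchical lattice with periodic boundary conditions and $d<\alpha<4d/3$, the window is centred at the infinite-volume critical point. This proves a conjecture of Hutchcroft.
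(iii) For the periodic hierarchical model with $J(x)=\|x\|^{-4d/3}$, the same limit holds, with masses of order $V^{2/3}(\log V)^{1/6}$ and distances of order $V^{1/3}(\log V)^{7/48}$. The limit fails for $4d/3<\alpha<2d$.
\end{abstract}
\maketitle

\section{Introduction}

The \erdos\ graph on $V$ vertices with edge probability $V^{-1}+\lambda V^{-4/3}$ has maximal components of size about $V^{2/3}$ and diameter about $V^{1/3}$. Aldous \cite{Al} found the limit law of the sizes. It was shown in \cite{ABG,ABGM} that the rescaled components converge to a sequence $\Crit(\lambda)$ of random compact metric measure spaces. Models with this limit form the \erdos\ universality class.

Chatterjee, Maniyar and Sen \cite[Theorems 2.3 and 2.10]{CMS} placed long-range percolation on the hierarchical lattice and on the torus in this class when the kernel decays with exponent $\alpha<5d/6$. They left open the rest of the non-summable range, $5d/6\le\alpha\le d$, and the summable range $d<\alpha<4d/3$ \cite[Open Problems 2.4 and 2.5]{CMS}. The second problem comes from Hutchcroft \cite[Section 7.1]{H1}, who determined the critical cluster volumes on the hierarchical lattice and showed that they stop being mean-field at $\alpha=4d/3$. He predicted \erdos\ behaviour under periodic boundary conditions for $\alpha<4d/3$, and suggested that it persists at $\alpha=4d/3$ with polylogarithmic corrections. For short-range models, the metric limit is known on the hypercube \cite{BBN}, the limit of the component sizes is known on high-dimensional tori \cite{BN}, and large clusters in high-dimensional $\bZ^d$ converge to the continuum random tree \cite{BH}.

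We solve both problems, on both spaces. On the hierarchical lattice we also settle the endpoint and find its logarithmic corrections. The correction to the mass is $(\log V)^{1/6}$, whereas $(\log V)^{1/2}$ was conjectured in \cite[Section 7.1]{H1}.

As in \cite{CMS}, we subtract a constant from the kernel and apply the universality theorem of \cite{BBBSW,BBSW} to the resulting subcritical clusters. In \cite{CMS} these clusters are compared with a branching process, and the error in that comparison causes the restriction $\alpha<5d/6$. We instead follow the truncated kernels $(\kappa-h)_+$ as $h$ varies. This truncation, and the use of differential equations for cluster moments along it, are due to Hutchcroft \cite{H1,H2}. For $\alpha<4d/3$ we add two ingredients. A continuity argument that runs from large scales down to small ones removes the need for any a priori estimate at criticality. Reimer's inequality lets us treat graph distances, which are not monotone.

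At $\alpha=4d/3$ we take the orders of the volume moments and of the volume tail from \cite{H1}. We then compute to second order how cycles shorten distances. The resulting exponent $3/16$ agrees with the non-rigorous $\eps$-expansion for long-range epidemics in \cite{JOWH}. (The bibliography of \cite{BH} lists a work on the intrinsic geometry of long-range clusters at and above the critical dimension. We have not seen it, and it may overlap with this computation.) The universality theorem does not apply directly at the endpoint, so the smallest clusters have to be removed and then put back.

\subsection{Organization of the paper}
Section~\ref{sec:res} states the results, and Section~\ref{sec:prelim} collects general tools. Section~\ref{sec:high} treats $\alpha<4d/3$, and Section~\ref{sec:crit} treats $\alpha\ge4d/3$.

\subsection{Relevant topologies}
A finite connected graph carries its graph distance and its counting measure. The operator $\scl(a,a')$ multiplies distances by $a$ and the measure by $a'$. Sequences of spaces converge in the product of the Gromov--Hausdorff--Prokhorov topologies.

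\section{Model description, main results, and related open problems}\label{sec:res}

Fix $d\ge1$ and $L\ge2$. The hierarchical lattice is the group $\bH=\bigoplus_{i\ge1}(\bZ/L\bZ)^d$, with $\|x\|=L^i$ when $i$ is the last nonzero coordinate of $x$. Let $\Lambda_n=\{x:\|x\|\le L^n\}$, and let $\Lambda_n^\perp$ be the subgroup on which the first $n$ coordinates vanish. The torus $(\bZ/n\bZ)^d$ carries the quotient $\ell^\infty$ distance. We write $\bV_n$ for either $\Lambda_n$ or this torus, and $V=|\bV_n|$.

A \emph{kernel} on an abelian group is a nonnegative symmetric function $\kappa$ of the nonzero elements. Put $|\kappa|=\sum_x\kappa(x)$. In the graph $G(\kappa)$, each pair $\{x,y\}$ is an edge independently with probability $1-e^{-\kappa(x-y)}$. Let $\cC_i(\kappa)$ be the $i$-th largest component, $K_x$ the cluster of $x$, and $K=K_0$. Let $\dd(x,y)$ be the graph distance \emph{plus one}. Define
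\[
\chi(\kappa)=\E|K|,\qquad u(\kappa)=\chi^{-3}\,\E|K|^2,\qquad b(\kappa)=\chi^{-2}\,\E\sum_{y\in K}\dd(0,y).
\]

\subsection{Main results: both models}
Let $J_n$ be kernels on $\bV_n$ such that, for fixed $A_1,A_2>0$,
\begin{equation}\label{eq:J}
A_1\|x\|^{-\alpha}\le J_n(x)\le A_2\|x\|^{-\alpha}.
\end{equation}
Put $z_n=\frac12\min J_n$. We call a positive sequence $(\beta_n)$ \emph{critical} if
\begin{equation}\label{eq:centre}
e_n:=\frac1{\chi\big(\beta_n(J_n-z_n)\big)}-(V-1)\beta_nz_n=o(V^{-1/3}).
\end{equation}
By continuity and monotonicity, exactly one choice of $\beta_n$ gives $e_n=0$. So critical sequences exist. All our limit theorems have the form
\begin{equation}\label{eq:main}
\Big(\scl\big(u_n^{2/3}b_n^{-1}V^{-1/3},\,u_n^{1/3}V^{-2/3}\big)\,\cC_i\big(\beta_nJ_n+\lambda u_n^{2/3}V^{-4/3}\big);\ i\ge1\Big)\weakc\Crit(\lambda).
\end{equation}

\begin{thm}\label{thm:A}
Fix $0<\alpha<4d/3$ and $\lambda\in\mathbb R$. Assume \eqref{eq:J}, and let $(\beta_n)$ be critical. Then \eqref{eq:main} holds whenever $u_n\sim u(\beta_n(J_n-z_n))$ and $b_n\sim b(\beta_n(J_n-z_n))$. Moreover:
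\begin{enumerate}
\item[(a)] If $\alpha\le d$, then $\beta_n|J_n|\to1$, and one can take $u_n=b_n=1$.
\item[(b)] If $\alpha>d$, then $\beta_n,u_n,b_n$ stay bounded away from $0$ and $\infty$. Suppose also that $J_n$ converges pointwise to a kernel $J$ on $\bH$ or $\bZ^d$. Then $\beta_n$ converges to the percolation threshold $\beta_c$ of $G(\beta J)$, and $u_n,b_n$ converge to constants $u_J,b_J$ that depend only on $J$.
\end{enumerate}
\end{thm}

\begin{rem}
The explicit centre used in \cite{CMS} is the value $\beta$ at which $p=1-e^{-\beta J_n}$ has total mass one. It is below the window when $5d/6<\alpha<d$. Indeed, two further steps of a non-backtracking walk have total weight at most $1-\sum p^2$. Hence $\chi\le2/\sum p^2=O(V^{2-2\alpha/d})=o(V^{1/3})$, and $\E|\cC_1|^2\le V\chi=o(V^{4/3})$.
\end{rem}

\subsection{Main results: hierarchical lattice at $\beta_c$}
For a summable kernel $J$ on $\bH$, periodic boundary conditions are given by $J_n^\per(x)=\sum_{z\in\Lambda_n^\perp}J(x+z)$, $x\in\Lambda_n\setminus\{0\}$. With free boundary conditions, $\beta_c$ lies below the window when $\alpha<4d/3$; see \cite[Section 1.2]{H1}.

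\begin{thm}\label{thm:B}
Let $d<\alpha<4d/3$, and let $J(x)\asymp\|x\|^{-\alpha}$ be a kernel on $\bH$. For every $\lambda\in\mathbb R$, \eqref{eq:main} holds with $J_n=J_n^\per$, $\beta_n=\beta_c$, $u_n=u_J$ and $b_n=b_J$.
\end{thm}

\begin{thm}\label{thm:C}
Let $J(x)=\|x\|^{-4d/3}$ on $\bH$. There are $u_*,b_*>0$ such that, for every $\lambda\in\mathbb R$, \eqref{eq:main} holds with $J_n=J_n^\per$, $\beta_n=\beta_c$, and
\[
u_n=u_*n^{-1/2},\qquad b_n=b_*n^{-3/16}.
\]
Thus masses are of order $n^{1/6}V^{2/3}$ and distances are of order $n^{7/48}V^{1/3}$.
\end{thm}

The range cannot be extended. Write $\gamma_i(\lambda)$ for the mass of the $i$-th space in $\Crit(\lambda)$. The next result follows quickly from \cite{H1}.

\begin{prop}\label{prop:D}
Let $J(x)=\|x\|^{-\alpha}$ on $\bH$, with $4d/3<\alpha<2d$. There are no $c_n>0$ and $\lambda\in\mathbb R$ for which $(c_n|\cC_i(\beta_cJ_n^\per)|;\,i\ge1)\weakc(\gamma_i(\lambda);\,i\ge1)$.
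\end{prop}

On the torus we do not treat $\alpha\ge4d/3$, and we do not show that $\beta_c$ itself lies in the window.

\begin{conj}
Prove the analogue of Theorem~\ref{thm:B} on the torus, and the analogue of Theorem~\ref{thm:C} on the torus when $d<6$.
\end{conj}

\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Cluster functionals and asymptotic notation}
In this section $\kappa$ is any kernel on a finite abelian group with $V$ elements. With $C$ ranging over clusters, put
\[
f_k(C)=\sum_{x,y\in C}\dd(x,y)^k,\quad S_p=\sum_C|C|^p,\quad X_{p,k}=\sum_C|C|^pf_k(C),\quad F=X_{0,1}.
\]
Let $m=u\chi^2$ and $\ell=b\chi$, so that
\[
\E S_2=V\chi,\qquad \E S_3=V\chi m,\qquad \E F=V\chi\ell .
\]
Let $H_0=1$ and $H_q=\sum_{i=1}^q\E|K|^i\,\E|K|^{q+1-i}$ for $q\ge1$.

For a vertex set $W$, let $X^W$ be the functional $X$ evaluated on the subgraph induced by the complement of $W$. Conditionally on some given clusters with union $W$, the rest of the graph has the law of that subgraph. Note that $S_p^W\le S_p$.

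Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the model, on $\lambda$, and on the orders of the moments involved. ``Whp'' means with probability tending to one.

\subsection{Correlation inequalities}

\begin{lem}\label{lem:tree}
\begin{enumerate}
\item[(a)] $\E|K|^2\le\chi^3$, $\E|K|^p\lesssim\chi^{2p-1}$, and $\E S_4\le3\chi^2\E S_3$.
\item[(b)] $\E X_{p,1}\lesssim\E F\sum_{p_1+p_2=p}H_{p_1}H_{p_2}$.
\item[(c)] Fix $W$ and $q\ge1$. Count the $(q+1)$-tuples in a common cluster for which some geodesic between two entries meets $W$. The expected count is $O(|W|H_q)$, and it is at most $|W|\chi^2$ when $q=1$.
\item[(d)] For integers $R\ge k$, the expected number of connected pairs $(x,y)$ with $\dd(x,y)\ge R$ is at most $V\chi^{k+1}/\binom Rk$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first two bounds are the tree-graph inequalities \cite{AN}. The third is of a type used in \cite{H2}. Given $x,y,z\in K$, root a spanning tree at $0$. Take the pair, say $y,z$, whose last common ancestor $v$ is deepest. The events $\{0,x,v\text{ are connected}\}$, $\{v\leftrightarrow y\}$ and $\{v\leftrightarrow z\}$ occur disjointly. Apply the BK inequality and sum.

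(b) Let $x,y,z_1,\dots,z_p$ lie in one cluster. Extend a geodesic from $x$ to $y$ to a spanning tree, and attach each $z_j$ to the point of the geodesic nearest to it in the tree. List the distinct attachment points in order as $v_1,\dots,v_k$, and put $v_0=x$, $v_{k+1}=y$. Then $\dd(x,y)\le\sum_{i=0}^k\dd(v_i,v_{i+1})$.

Fix $i$, and fix which $z_j$ attach to which point. If $i\ge1$, two open trees start at $v_i$. One reaches the $z_j$ attached at $v_i$. The other reaches $x$ and the $z_j$ attached earlier. If $i<k$, there are two similar trees at $v_{i+1}$. These trees and the segment from $v_i$ to $v_{i+1}$ are edge-disjoint. The event $\{\dd(v_i,v_{i+1})=r\}$ is certified by the segment together with all \emph{closed} edges, so it occurs disjointly from the connections given by the trees. Apply Reimer's inequality \cite{R}, multiply by $r$, and sum over $r$ and all the points. The result is at most $\E F\cdot H_{p_1}H_{p-p_1}$, where $p_1$ counts the $z_j$ attached at $v_1,\dots,v_i$.

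(c) Extend the geodesic to a spanning tree and split it at a point $v\in W$ of the geodesic. The entries fall into two nonempty groups that are joined to $v$ by edge-disjoint trees. Apply BK.

(d) Each choice of $k$ vertices on a geodesic gives $k+1$ disjoint connections. Apply BK.
\end{proof}

\begin{lem}\label{lem:var}
$\var S_p\le\E S_{2p}$ and $\E(S_p-\E S_p)^4\le3(\E S_{2p})^2+\E S_{4p}$.
\end{lem}

\begin{proof}
For nondecreasing $\phi$, conditioning on one cluster gives
\[
\E[S_p\phi(S_p)]\le\sum_W\pr(W\text{ is a cluster})\,|W|^p\,\E\phi(S_p+|W|^p).
\]
Take $\phi(x)=x-\E S_p$, and then $\phi(x)=(x-\E S_p)^3$.
\end{proof}

\subsection{Differential inequalities}
Put $\Theta(\kappa)=|\kappa|+1/\chi(\kappa)$.

\begin{lem}\label{lem:flow}
Let $\mu\le1$ be a kernel, and let primes denote $t$-derivatives along $\kappa+t\mu$. Then
\begin{align*}
0&\le|\mu|\chi-(\log\E S_2)'\le\chi^2m,\\
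0&\le3|\mu|\chi-(\log\E S_3)'\le3\chi^2\,\E S_4/\E S_3,\\
0&\le2|\mu|\chi-(\log\E F)'\le(2\chi^2\E X_{1,1}+\E X_{2,1})/\E F .
\end{align*}
Consequently
\begin{equation}\label{eq:flow}
0\le\Theta'\le\chi^3,\qquad|(\log u)'|+|(\log b)'|\lesssim\chi^4 .
\end{equation}
\end{lem}

\begin{proof}
Let $\Delta_{vv'}X$ be the change in $X$ when the edge $\{v,v'\}$ is added. Then $(\E X)'=\sum_{\{v,v'\}}\mu(v-v')\,\E\Delta_{vv'}X$. For $X=S_2,S_3,F$ respectively, write $X=\sum_vg_v$ with $g_v=|K_v|$, $|K_v|^2$, $\sum_{x\in K_v}\dd(v,x)$, and put
\begin{equation}\label{eq:kX}
k_{S_2}=1,\qquad k_{S_3}=3,\qquad k_F=2 .
\end{equation}
If the new edge joins two clusters, then $\dd(x,y)=\dd(x,v)+\dd(v',y)$ for $x\in K_v$ and $y\in K_{v'}$. So such edges contribute
\[
k_X\sum_{v,v'}\mu(v-v')\,\E\big[g_v|K_{v'}|;\ v\not\leftrightarrow v'\big].
\]
Condition on $K_v$, with vertex set $W$. For each $v'$, the conditional mean of $|K_{v'}|\mathbf 1_{v'\notin W}$ is at most $\chi$. By Lemma~\ref{lem:tree}(c), the deficits sum over $v'$ to $\E(S_2-S_2^W)\le|W|\chi^2$. The contribution is therefore at most $k_X|\mu|\chi\E X$, and falls short of this by at most $k_X\chi^2\E\sum_vg_v|K_v|$.

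Edges inside a cluster affect only $F$, and their total contribution lies in $[-\E X_{2,1},0]$. This proves the three bounds. Now \eqref{eq:flow} follows from Lemma~\ref{lem:tree}(a) and (b), since $H_q\lesssim\chi^{2q}$.
\end{proof}

\subsection{The universality theorem}
We refer to \cite[Section 3]{CMS} for the construction of $\Crit(\lambda)$. Its masses satisfy $\gamma_1(\lambda)>\gamma_2(\lambda)>\dots>0$ almost surely \cite{Al}.

For each $n$, take $q>0$, finitely many compact metric probability spaces $(M_i,d_i,\mu_i)$, and weights $x_i>0$. Give $M_i$ the measure $x_i\mu_i$. Independently for each pair $i\ne j$, with probability $1-e^{-qx_ix_j}$, join a $\mu_i$-random point to a $\mu_j$-random point by an edge of length one. Put
\[
\sigma_k=\sum_ix_i^k,\qquad\tau=\sum_ix_i^2\iint d_i\,d\mu_i\,d\mu_i,\qquad D=\max_i\diam M_i .
\]

\begin{thm}[{\cite[Theorem 3.4]{BBBSW}, \cite{Al}; see \cite[Section 3]{CMS}}]\label{thm:univ}
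Suppose that $\sigma_3/\sigma_2^3\to1$ and $q-1/\sigma_2\to\lambda$. Suppose also that, for some $\eta_0,r_0>0$, the quantities
\[
\frac{x_{\max}}{\sigma_2},\quad\frac{x_{\max}}{\sigma_2^{3/2+\eta_0}},\quad\frac{\sigma_2^{r_0}}{x_{\min}},\quad\frac{D\sigma_2^{3/2-\eta_0}}{\sigma_2+\tau},\quad\frac{\sigma_2x_{\max}D}{\tau}
\]
tend to zero. Then the components, ranked by mass and with distances multiplied by $\sigma_2^2/(\sigma_2+\tau)$, converge in law to $\Crit(\lambda)$. For each fixed rank, the surplus of the component, viewed as a graph on the indices $i$, is tight.
\end{thm}

We use the following consequence. Its last step is the coupling used in \cite{CMS}.

\begin{lem}\label{lem:blob}
For each $n$, take a random finite graph, and call its components \emph{blobs}. Let $a,t,\delta,\ell>0$ be deterministic, with $\delta\to0$, $\liminf\ell>1$ and $t/a^2-1/\delta\to\lambda$. Assume:
\begin{enumerate}
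\item[(i)] $a^2S_2=\delta+o_P(\delta^2)$, $a^3S_3=(1+o_P(1))\delta^3$, and $a^2F=(1+o_P(1))\delta\ell$;
\item[(ii)] for some fixed $r$, whp every blob $B$ has $\delta^r\le a|B|\le\delta^{19/10}$ and $\diam B\le\ell\delta^{-1/10}$.
\end{enumerate}
Add each pair of vertices as an edge independently with probability $1-e^{-t}$. Then the ranked components, rescaled by $\scl(\delta/\ell,a)$, converge in law to $\Crit(\lambda)$.
\end{lem}

\begin{proof}
By Skorokhod's representation we may condition on the blobs and treat (i) and (ii) as deterministic. Put $x_i=a|B_i|$ and $q=t/a^2$. Give each pair of vertices a Poisson$(t)$ number of new edges. First keep only one uniformly chosen new edge between each pair of adjacent blobs. This is the model of Theorem~\ref{thm:univ}, with $\sigma_2+\tau=a^2F$ and $\tau\sim\delta(\ell-1)$. Its hypotheses hold with $\eta_0=1/10$ and $r_0=r+1$, and $\sigma_2^2/(\sigma_2+\tau)\sim\delta/\ell$.

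Given the kept edges, the probability that a component $\cC$ contains a discarded edge is at most
\[
\sum_{i\in\cC}qx_i^2+\sum_{\{i,j\}\in E(\cC)}qx_ix_j\le qx_{\max}\big(2\,\mathrm{mass}(\cC)+x_{\max}\,\mathrm{surplus}(\cC)\big).
\]
This tends to zero in probability for each fixed rank.
\end{proof}

When the blobs are the clusters of a kernel with parameters $\chi,u,b$, we take $\ell=b\chi$ and
\begin{equation}\label{eq:param}
a=u^{1/3}V^{-2/3},\qquad\delta=u^{2/3}\chi V^{-1/3}.
\end{equation}
Then $a^2\E S_2=\delta$, $a^3\E S_3=\delta^3$, $a^2\E F=\delta\ell$ and $am=\delta^2$. The scaling $\scl(\delta/\ell,a)$ is the one in \eqref{eq:main}, and the condition on $t$ becomes
\begin{equation}\label{eq:t}
Vt=1/\chi+(\lambda+o(1))\,u^{2/3}V^{-1/3}.
\end{equation}

\section{Proofs: $\alpha<4d/3$}\label{sec:high}

Let $(\beta_n)$ be critical. Put $\kappa=\beta_nJ_n$, $h_*=\beta_nz_n$ and $h^*=\beta_nA_2$. For $h_*\le h\le h^*$ let
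\[
\kappa_h=(\kappa-h)_+,\qquad T(h)=|\kappa|-|\kappa_h|,\qquad I(h)=\int_{h_*}^hT(y)^{-4}\,dy .
\]
Write $\chi(h),u(h),b(h)$ for the parameters of $\kappa_h$. All three equal one at $h=h^*$. The path $h\mapsto\kappa_h$ is piecewise linear with slopes in $[-1,0]$, so \eqref{eq:flow} applies to it.

\subsection{Estimates for the truncated kernels}
Counting points in balls gives
\begin{equation}\label{eq:T}
T(h)/\beta_n\asymp
\begin{cases}V^{1-\alpha/d},&\alpha<d,\\ \log(2+Vh/\beta_n),&\alpha=d,\\ (h/\beta_n)^{1-d/\alpha},&\alpha>d.\end{cases}
\end{equation}
Since $\Theta$ is increasing, $|\kappa|+e_n=\Theta(\kappa_{h_*})\ge\Theta(0)=1$. Thus $\beta_n\gtrsim1/|J_n|$. It follows that $T(h_*)=(V-1)h_*\gtrsim V^{-1/3+c}$ for some $c>0$, and hence $e_n=o(T(h_*))$. Integrating \eqref{eq:flow},
\begin{equation}\label{eq:sandwich}
T(h)+e_n-\int_{h_*}^h\chi(y)^3\,dy\le\frac1{\chi(h)}\le T(h)+e_n .
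\end{equation}

\begin{lem}\label{lem:boot}
For large $n$, if $I(h)\le1/40$, then $\chi(h)\le2/T(h)$ and
\[
|T(h)+e_n-1/\chi(h)|\le8I(h)T(h),\qquad\Big|\log\frac{u(h)}{u(h_*)}\Big|+\Big|\log\frac{b(h)}{b(h_*)}\Big|\lesssim I(h).
\]
\end{lem}

\begin{proof}
Take $n$ so large that $|e_n|\le T(h_*)/4$. Then $\chi(h_*)<2/T(h_*)$. Suppose $\chi\le2/T$ on $[h_*,h']$, where $h'\le h$. Since $T$ is increasing, the integral in \eqref{eq:sandwich} up to $h'$ is at most $8I(h')T(h')\le T(h')/5$. So $1/\chi(h')\ge\frac{11}{20}T(h')$. By continuity, $\chi\le2/T$ on all of $[h_*,h]$. The remaining claims follow from \eqref{eq:sandwich} and \eqref{eq:flow}.
\end{proof}

Suppose $\alpha\le d$. Then \eqref{eq:T} gives $I(h^*)\lesssim\beta_n^{-3}|J_n|^{-4}\lesssim1/|J_n|\to0$. (For $\alpha=d$, split the integral at $\beta_nV^{-1/2}$.) Lemma~\ref{lem:boot} at $h=h^*$ yields
\begin{equation}\label{eq:a}
\beta_n|J_n|\to1,\qquad u(h_*)\to1,\qquad b(h_*)\to1 .
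\end{equation}

Suppose $d<\alpha<4d/3$. Then $\beta_n\gtrsim1$, and
\begin{equation}\label{eq:I}
I(h)\lesssim\beta_n^{-3}(h/\beta_n)^{4d/\alpha-3},
\end{equation}
where the exponent $4d/\alpha-3$ is positive. So Lemma~\ref{lem:boot} applies at $h=\beta_nz$ for a small fixed $z>0$. It gives $1\le\chi(\beta_nz)\lesssim1/\beta_n$. Thus $\beta_n\asymp1$, and $\chi$ is bounded on $[\beta_nz,h^*]$. Hence $\int_{h_*}^{h^*}\chi^4\lesssim1$, and \eqref{eq:flow} gives
\begin{equation}\label{eq:b}
\beta_n\asymp u(h_*)\asymp b(h_*)\asymp1 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:A}}
Take as blobs the clusters of $\kappa_{h_*}=\kappa-h_*$, and put $t=h_*+\lambda u_n^{2/3}V^{-4/3}$. We check the hypotheses of Lemma~\ref{lem:blob} with the parameters \eqref{eq:param}.

We have $h_*\lesssim1/V$, so \eqref{eq:t} follows from \eqref{eq:centre}. By \eqref{eq:a} and \eqref{eq:b}, $u\asymp b\asymp1$. Also $\chi\sim1/T(h_*)$, so $V^{-1/3}\lesssim\delta\lesssim V^{-c}$. Since $\kappa_{h_*}\ge\kappa/2$ and $|\kappa|\ge1-o(1)$, we have $\liminf\chi>1$. Therefore $\ell\ge2-1/\chi$ satisfies $\liminf\ell>1$.

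Fix a small $\eps>0$, and let $R=\lceil\chi V^\eps\rceil$. Use Lemma~\ref{lem:tree}(a) and (d) with high moments. They show that whp all blobs have size at most $\chi^2V^\eps$ and diameter less than $R$. As $a\asymp V^{-2/3}$, this gives (ii).

By Lemmas~\ref{lem:tree}(a) and~\ref{lem:var}, $S_2$ and $S_3$ have relative variance $O(\chi^3/V)=O(\delta^3)$. This gives the first two parts of (i).

For the third, define $F_R$ like $F$, with $\dd$ replaced by $\min\{\dd,R\}$. By Lemma~\ref{lem:tree}(d), $\E(F-F_R)=o(1)$. Deleting $W$ can lengthen a distance only if a geodesic meets $W$. So Lemma~\ref{lem:tree}(c) gives $\E F_R^W\le\E F_R+R|W|\chi^2$. Conditioning on one cluster,
\[
\var F_R\le R^2\,\E S_4+R^2\chi^2\,\E S_3\lesssim V^{1+2\eps}\chi^7=o\big((\E F)^2\big).
\]
Thus (i) holds, and Lemma~\ref{lem:blob} proves \eqref{eq:main}.

It remains to prove the convergence statements in (b). Pass to a subsequence along which $\beta_n\to\beta\in(0,\infty)$. Fix a small $h>0$. The kernels $\kappa_h$ have bounded range and converge to $\kappa_h^\infty=(\beta J-h)_+$. Their susceptibilities are bounded, and so are all moments of $|K|$, by Lemma~\ref{lem:tree}(a). Hence $\chi(h),u(h),b(h)$ converge to the parameters of $\kappa_h^\infty$. Also $T(h)\to T^\infty(h):=\sum_x\min\{\beta J(x),h\}\asymp h^{1-d/\alpha}$. By \eqref{eq:sandwich}, Lemma~\ref{lem:boot} and \eqref{eq:I},
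\begin{equation}\label{eq:inf}
0\le T^\infty(h)-1/\chi(\kappa_h^\infty)\lesssim h^{4d/\alpha-3}\,T^\infty(h).
\end{equation}
Letting $h\downarrow0$ gives $\chi(\beta J)=\infty$.

Now let $\beta'<\beta$ and $\nu=(\beta'J-\kappa_h^\infty)_+$. We have $\nu\le\min\{\beta J,h\}$ everywhere. On the set $\{\beta J\le h\}$, which carries a proportion of $T^\infty(h)$ bounded away from zero, we have $\nu=\beta'J$. So $|\nu|\le(1-c')T^\infty(h)$, with $c'>0$ independent of $h$. By \eqref{eq:inf}, $|\nu|\chi(\kappa_h^\infty)<1$ for small $h$. Decomposing a path at its $\nu$-edges and applying BK gives
\[
\chi(\beta'J)\le\sum_{k\ge0}|\nu|^k\chi(\kappa_h^\infty)^{k+1}<\infty .
\]
The susceptibility is finite exactly below $\beta_c$ \cite{AN,DT}, so $\beta=\beta_c$.

Finally, $\log u(h_*)-\log u(h)=O(h^{4d/\alpha-3})$ uniformly in $n$. Therefore $u(h_*)$ converges to $u_J:=\lim_{h\downarrow0}u(\kappa_h^\infty)$. The same argument applies to $b$. \qed

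\subsection{Proof of Theorem~\ref{thm:B}}
We have $0\le J_n^\per-J\lesssim V^{-\alpha/d}$ on $\Lambda_n\setminus\{0\}$. So $J_n^\per$ satisfies \eqref{eq:J} and converges to $J$. By Theorem~\ref{thm:A}, it suffices to show that the constant sequence $\beta_c$ is critical.

Let $h=CV^{-\alpha/d}$, with $C$ so large that $h\ge\beta_cz_n$ and $\kappa'=(\beta_cJ-h)_+$ is supported in $\Lambda_n$. Let $\kappa''=\beta_c(J_n^\per-z_n)$. Then $0\le\kappa''-\kappa'\lesssim V^{-\alpha/d}$. Put $\eps_n=V^{2\alpha/d-3}$, which is $o(V^{-1/3})$. By \eqref{eq:inf}, and because $|J|-|J_n^\per|=O(V^{-\alpha/d})=O(\eps_n)$,
\[
\Theta(\kappa')=\beta_c|J|+O(\eps_n),\qquad\Theta(\kappa'')=\beta_c|J|+e_n+O(\eps_n).
\]
Since $\Theta(\kappa'')\ge\Theta(\kappa')$, we get $e_n\ge-O(\eps_n)$. Hence $\chi(\kappa'')\lesssim V^{\alpha/d-1}$. Now \eqref{eq:flow}, along the segment from $\kappa'$ to $\kappa''$, gives
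\[
\Theta(\kappa'')-\Theta(\kappa')\lesssim\chi(\kappa'')^3V^{-\alpha/d}\lesssim\eps_n .
\]
Thus $e_n=O(\eps_n)$. \qed

\section{Proofs: $\alpha\ge4d/3$}\label{sec:crit}

Let $J(x)=\|x\|^{-\alpha}$ on $\bH$, $\kappa_h=(\beta_cJ-h)_+$, and $h_j=\beta_cL^{-j\alpha}$. The kernel $\kappa_{h_{n+1}}$ is supported in $\Lambda_n$. Its cluster of the origin, $K^{(n)}$, is the one called $K_n$ in \cite{H1}. The exponent in that paper is our $\alpha-d$.

\begin{thm}[{\cite[Section 1.2]{H1}}]\label{thm:H}
Let $K^\infty$ be the cluster of the origin in $G(\beta_cJ)$, and let $V=L^{nd}$. For each integer $p\ge1$, and all $n\ge1$ and $k\ge2$:
\begin{enumerate}
\item[(a)] If $\alpha=4d/3$, then
\[
\E|K^{(n)}|^p\asymp n^{-(p-1)/2}V^{(2p-1)/3},\qquad\pr(|K^\infty|\ge k)\asymp(\log k)^{1/4}k^{-1/2}.
\]
\item[(b)] If $4d/3<\alpha<2d$, then
\[
\E|K^{(n)}|^p\asymp V^{-1+(p+1)\alpha/(2d)},\qquad\pr(|K^\infty|\ge k)\asymp k^{1-2d/\alpha}.
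\]
\end{enumerate}
\end{thm}

Until Section~\ref{sec:D}, $\alpha=4d/3$.

\subsection{First-order estimates}
Call the interval $[h_{j+1},h_j]$ \emph{level $j$}. During level $j$, all functionals refer to $G(\kappa_h)$ on $\Lambda_j$, and $N=L^{jd}$. As $h$ decreases, every pair in $\Lambda_j$ receives an edge at rate one. Level $j+1$ starts from $L^d$ independent copies of the final configuration of level $j$. So means and covariances of sums over clusters, divided by $N$, are continuous in $h$.

Define a time $s$ by $ds=-N\chi\,dh$, with $s=1$ at $h_1$. A dot denotes $d/ds$. Put $w=m^2/(N\chi)$. By Theorem~\ref{thm:H}(a) and monotonicity, each level has $s$-length of order one, and
\begin{equation}\label{eq:orders}
\chi\asymp N^{1/3},\quad u\asymp s^{-1/2},\quad w\asymp s^{-1},\quad\E S_p\lesssim N\chi m^{p-2}\ \ (p\ge2).
\end{equation}
In particular $H_q\lesssim m^q/u$.

Put $\cL X=\sum_{\{v,v'\}}\Delta_{vv'}X$ and $\Gamma(X,Y)=\sum_{\{v,v'\}}\Delta_{vv'}X\,\Delta_{vv'}Y$. Within a level,
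\begin{equation}\label{eq:gen}
\begin{gathered}
N\chi\,\frac{d}{ds}\E X=\E\cL X,\\
N\chi\,\frac{d}{ds}\cov(X,Y)=\cov(\cL X,Y)+\cov(X,\cL Y)+\E\Gamma(X,Y).
\end{gathered}
\end{equation}
For $X\in\{S_2,S_3,F\}$, with $k_X$ as in \eqref{eq:kX}, we have
\begin{equation}\label{eq:L}
\cL X=k_XXS_2-R_X,\qquad R_{S_2}=S_4,\quad R_{S_3}=3S_5,\quad R_F=2X_{2,1}+Y,
\end{equation}
where
\[
Y=\sum_C\ \sum_{x,y,v,v'\in C}\big(\dd(x,y)-\dd(x,v)-\dd(v',y)\big)_+\le X_{2,1}.
\]
The term $Y$ is the total shortening caused by edges inside clusters. Here we used that at most one orientation of a new edge can shorten the distance from $x$ to $y$, which follows from the triangle inequality.

By Lemma~\ref{lem:var} and \eqref{eq:L}, $\E\cL S_2=(N\chi)^2(1+O(w))$. Equivalently, $\frac d{dh}\chi^{-1}=N(1+O(w))$. Since $\chi\to\infty$ as $h\downarrow0$,
\begin{equation}\label{eq:loc}
\frac1{\chi(h_{n+1})}=\big(1+O(1/n)\big)T_n,\qquad T_n:=\sum_{j>n}L^{jd}(h_j-h_{j+1})=c_0L^{-nd/3},
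\end{equation}
for a constant $c_0>0$.

\begin{lem}\label{lem:slow}
$\dot\chi/\chi=1+O(s^{-1/3})$, $\dot m/m=2+O(s^{-1/3})$, and $\dot\ell/\ell=1+O(s^{-1/3})$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:tree}(b) gives $\E X_{p,1}\lesssim m^pu^{-2}\E F$ for every $p$. By H\"older's inequality,
\[
\E X_{p,1}\le(\E F)^{5/6}(\E X_{6p,1})^{1/6}\lesssim m^pu^{-1/3}\E F .
\]
Apply Lemma~\ref{lem:flow} with $|\mu|=N-1$, and divide by $N\chi$. By \eqref{eq:orders}, each error is $O(u^{2/3})$.
\end{proof}

\subsection{Moments and concentration}
Write $\bar X=X-\E X$, and let $\|\cdot\|_r$ be the $L^r$ norm.

\begin{lem}\label{lem:mom}
For integers $p,k\ge0$ and $r\ge1$, $\|X_{p,k}\|_r\lesssim N\chi m^p\ell^k$.
\end{lem}

\begin{proof}
For positive integers $\mathbf k=(k_1,\dots,k_r)$ with sum $|\mathbf k|$, put
\[
\Psi_{\mathbf k}=\E\sum_{C_1,\dots,C_r\text{ distinct}}\ \prod_if_{k_i}(C_i),\qquad\psi_{\mathbf k}=\frac{\Psi_{\mathbf k}}{(N\chi)^r\ell^{|\mathbf k|}} .
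\]
We first show that $\psi_{\mathbf k}$ is bounded. We use induction on $|\mathbf k|$ and, for fixed $|\mathbf k|$, downward induction on $r$. Note that $\psi_{(1)}=1$.

Expand the product as a sum over pairs $(x_i,y_i)$. A new edge $\{v,v'\}$ increases a summand only if it newly connects one of these pairs. In that case $r+1$ distinct clusters are involved, and the new factor is $(\dd(x_i,v)+\dd(v',y_i))^{k_i}$. Expand this binomially. The two extreme terms each contain a sum of $|C|^2$ over the extra cluster, whose conditional mean is at most $N\chi$. The other terms are of the form $\Psi_{\mathbf k'}$, where $\mathbf k'$ has $r+1$ parts and $|\mathbf k'|=|\mathbf k|$. By Lemma~\ref{lem:slow} and induction,
\[
\dot\psi_{\mathbf k}\le(r-|\mathbf k|+o(1))\psi_{\mathbf k}+O(1).
\]
At a change of level, sort the clusters by the sub-block containing them. This shows that $\psi_{\mathbf k}$ is replaced by $L^{-d(r-1)}\psi_{\mathbf k}+O(1)$. If $\mathbf k\neq(1)$, then $|\mathbf k|>r$ or $r\ge2$. In either case, over each sufficiently late level, $\psi_{\mathbf k}$ is multiplied by at most a fixed factor less than one and increased by $O(1)$. So it is bounded.

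Now let $g(C)=(|C|/m)^pf_k(C)/\ell^k$. For integers $i\ge1$, Jensen's inequality and the bound $xy\le x^2+y^2$ give
\[
g(C)^i\le m^{2i-2}\Big(|C|^2(|C|/m)^{2pi+4i-4}+f_{2ki}(C)/\ell^{2ki}\Big).
\]
Expand $\E(\sum_Cg(C))^r$ according to which clusters coincide, and use this bound. Each factor that depends only on a cluster size can be removed at the cost of its mean, because $S_{p'}^W\le S_{p'}$ for all $p'\ge2$. The remaining factors form some $\Psi_{\mathbf k}$. So a group of $i$ coinciding clusters contributes $O(m^{2i-2}N\chi)=O((N\chi)^i)$.
\end{proof}

\begin{lem}\label{lem:conc}
$\|\bar S_2\|_4\lesssim\sqrt w\,N\chi$, and $\|\bar X\|_2\lesssim\sqrt w\,\E X$ for $X\in\{S_2,S_3,F\}$.
\end{lem}

\begin{proof}
The claims about $S_2$ and $S_3$ follow from Lemma~\ref{lem:var} and \eqref{eq:orders}. For $F$, write $\cL F=2N\chi F+2F\bar S_2-R_F$. By Lemma~\ref{lem:mom},
\[
\|2F\bar S_2-R_F\|_2\lesssim\sqrt w\,N\chi\,\E F .
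\]
Treating edges between clusters and edges inside clusters separately, Cauchy--Schwarz gives $\Gamma(F,F)\lesssim X_{1,2}S_3+X_{4,2}$. Hence $\E\Gamma(F,F)\lesssim(N\chi m\ell)^2$.

The ratio $y=\var F/(N\chi m^2\ell^2)$ is continuous across levels. By \eqref{eq:gen} and Lemma~\ref{lem:slow},
\[
\dot y\le(4-7+o(1))y+O(\sqrt y+1).
\]
So $y$ is bounded, which is the claim.
\end{proof}

\subsection{Distances between a few vertices}

\begin{lem}\label{lem:const}
Up to factors $1+O(s^{-1/14})$,
\begin{gather*}
\E S_4=3N\chi m^2,\qquad\E S_5=15N\chi m^3,\qquad\E X_{1,1}=2N\chi m\ell,\\
\E X_{2,1}=8N\chi m^2\ell,\qquad\E Y=\tfrac14N\chi m^2\ell .
\end{gather*}
\end{lem}

\begin{proof}
For $2\le p\le5$ and real $\xi=(\xi_{ij})$ indexed by the pairs in $\{1,\dots,p\}$, define
\begin{align*}
Q_p(\xi)&=\frac1N\,\E\sum_C\sum_{x\in C^p}\exp\Big(\mathrm i\sum_{i<j}\xi_{ij}\dd(x_i,x_j)\Big),\\
\tilde Q_p(\xi)&=u^{p-2}\sum_{\mathsf t}\prod_{e\in\mathsf t}\big(\chi^{-1}-\mathrm ib\,\xi(e)\big)^{-1}.
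\end{align*}
Here $\mathsf t$ ranges over the unrooted binary trees with leaves $1,\dots,p$, and $\xi(e)$ is the sum of $\xi_{ij}$ over the pairs separated by $e$. Thus $\tilde Q_p/(\chi m^{p-2})$ is the sum over $\mathsf t$ of the characteristic functions of the leaf distances, when the edge lengths are independent exponentials of mean $\ell$. We show that $Q_p$ is close to $\tilde Q_p$.

\emph{Step 1: a common equation.} For a nonempty proper subset $I$ of $\{1,\dots,p\}$, define $\xi^I$ on $I\cup\{*\}$ by keeping $\xi_{ij}$ for $i,j\in I$ and setting $\xi_{i*}=\sum_{j\notin I}\xi_{ij}$. We claim that, uniformly in $\xi$,
\begin{equation}\label{eq:Q}
\dot Q_p(\xi)=\frac1\chi\sum_{\{I,I^c\}}Q_{|I|+1}(\xi^I)\,Q_{|I^c|+1}(\xi^{I^c})+O(s^{-1/3}\chi m^{p-2}),
\end{equation}
and that $\tilde Q_p$ satisfies the same equation.

Edges inside clusters contribute $O(\E S_{p+2}/(N^2\chi))=O(w\chi m^{p-2})$ to $\dot Q_p$. An edge between two clusters creates tuples that split as $\{I,I^c\}$. Such tuples contribute $(N^2\chi)^{-1}\E\sum_{C\ne C'}\phi(C)\phi'(C')$, where $\phi$ and $\phi'$ are the cluster sums defining $Q_{|I|+1}(\xi^I)$ and $Q_{|I^c|+1}(\xi^{I^c})$. Condition on $C$, with vertex set $W$. Deleting $W$ changes a term of $\sum_{C'}\phi'(C')$ only if its tuple is counted in Lemma~\ref{lem:tree}(c). So the expectation factorizes up to an error
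\[
O\big(\E S_{|I|+2}\,H_{|I^c|}\big)=O(N\chi^3m^{p-1}).
\]
After division by $N^2\chi$, this is $O(u\chi m^{p-2})$. This proves \eqref{eq:Q}.

By Lemma~\ref{lem:slow}, $\dot u/u$ and $\dot b/b$ are $O(s^{-1/3})$. Each edge factor $\varphi$ of $\tilde Q_p$ therefore satisfies $\dot\varphi=\varphi^2/\chi+O(s^{-1/3}\chi)$. Cutting $\mathsf t$ at the differentiated edge gives \eqref{eq:Q} for $\tilde Q_p$.

\emph{Step 2: stability.} Fix a large time $s_0$ and any $\Xi\ge1$. Put $\sigma=\frac16\log s_0$ and $s_1=s_0-\sigma$. Let $\eps_p(s)$ be the supremum of $|Q_p-\tilde Q_p|/(\chi m^{p-2})$ over $\|\xi\|_1\le\Xi/\ell(s_0)$. It is bounded uniformly in $\Xi$, and $\|\xi^I\|_1\le\|\xi\|_1$.

In \eqref{eq:Q}, the function $Q_p$ occurs $p$ times, each time multiplied by a factor $Q_2/\chi$ of modulus at most one. The normalization $\chi m^{p-2}$ grows at rate $2p-3+O(s^{-1/3})$. Hence, in integrated form on $[s_1,s_0]$,
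\[
\dot\eps_p\le(3-p)\eps_p+O\Big(s_0^{-1/3}+\sum_{2\le p'<p}\eps_{p'}\Big).
\]
The functions $Q_2$ and $\tilde Q_2$ agree to first order at $\xi=0$, and $Q_3(0)=\tilde Q_3(0)$. Also $\ell(s_1)\asymp e^{-\sigma}\ell(s_0)$. So Lemma~\ref{lem:mom} gives
\[
\eps_2(s_1)\lesssim\Xi^2e^{-2\sigma},\qquad\eps_3(s_1)\lesssim\Xi e^{-\sigma}.
\]
Solving in order, we find $\eps_2\lesssim\Xi^2s_0^{-1/6}$ and $\eps_3\lesssim\sigma\Xi^2s_0^{-1/6}$ on $[s_1,s_0]$. For $p=4,5$ the coefficient $3-p$ is negative, and $\eps_p(s_0)\lesssim\sigma\Xi^2s_0^{-1/6}$. Thus, for all $\xi$,
\begin{equation}\label{eq:Four}
|Q_p(\xi)-\tilde Q_p(\xi)|\lesssim(1+\ell\|\xi\|_1)^2\,s^{-1/7}\chi m^{p-2}.
\end{equation}

\emph{Step 3: the constants.} There are $3$ trees for $p=4$ and $15$ for $p=5$. Taking $\xi=0$ gives the first two claims.

Next let $Z$ be a fixed linear combination of the $\dd(x_i,x_j)/\ell$. Consider its distribution under each of the two finite measures with transforms $Q_p/(\chi m^{p-2})$ and $\tilde Q_p/(\chi m^{p-2})$. Both have bounded second moments, by Lemma~\ref{lem:mom}. Put $\eta=s^{-1/14}$, and use
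\[
Z=\frac{\sin\eta Z}\eta+O(\eta Z^2),\qquad|Z|=\frac2\pi\int_\eta^{1/\eta}\frac{1-\cos yZ}{y^2}\,dy+O\big(\eta(1+Z^2)\big).
\]
By \eqref{eq:Four}, the two integrals of $Z$ differ by $O(\eta)$, and so do those of $Z_+$.

For $p=3$, the path between two leaves has $2$ edges. For $p=4$, it has $2$, $3$ and $3$ edges in the three trees. This gives $\E X_{1,1}$ and $\E X_{2,1}$. The summand in $Y$ is positive only in the tree that pairs $x$ with $v$ and $y$ with $v'$. There it equals $\ell(E_0-E_1-E_2)_+$, with independent standard exponentials $E_i$. Its mean is $\ell\,\pr(E_0>E_1+E_2)=\ell/4$.
\end{proof}

\subsection{Asymptotics for $u$ and $b$}

\begin{prop}\label{prop:logs}
There are $u_*,b_*>0$ such that $u(h_{n+1})\sim u_*n^{-1/2}$ and $b(h_{n+1})\sim b_*n^{-3/16}$.
\end{prop}

The second-order calculation for $S_2$ and $S_3$ goes back to \cite{H1}. We redo it alongside the one for $F$.

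\begin{proof}
For $X\in\{S_2,S_3,F\}$, put
\[
c_X=\frac{\cov(X,S_2)}{m^2\E X},\qquad g_X=\frac{\E\Gamma(X,S_2)}{N\chi m^2\E X},\qquad r_X=\frac{\E R_X}{m^2\E X}.
\]
The ratio $c_X$ is continuous across levels, and is bounded by Lemma~\ref{lem:conc}. Summing over pairs of distinct clusters gives
\begin{gather*}
\Gamma(S_2,S_2)=2(S_3^2-S_6),\qquad\Gamma(S_3,S_2)=6(S_4S_3-S_7),\\
\Gamma(F,S_2)=4(X_{1,1}S_3-X_{4,1}).
\end{gather*}
By Lemmas~\ref{lem:mom} and~\ref{lem:conc}, the subtracted terms are of relative order $w$, and the products factorize in expectation with relative error $O(\sqrt w)$. Lemma~\ref{lem:const} then gives the rows $g_X$ and $r_X$ of the following table, up to $O(s^{-1/14})$.
\[
\begin{array}{c|ccc}
X&S_2&S_3&F\\\hline
k_X&1&3&2\\
g_X&2&18&8\\
r_X&3&45&65/4\\
c_X&2&12&6
\end{array}
\]
To obtain the last row, use
\begin{align*}
\cov(XS_2,S_2)&=\E X\var S_2+N\chi\cov(X,S_2)+\E[\bar X\bar S_2^2],\\
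\cov(X,S_2^2)&=2N\chi\cov(X,S_2)+\E[\bar X\bar S_2^2].
\end{align*}
By Cauchy--Schwarz and Lemmas~\ref{lem:mom} and~\ref{lem:conc}, each of $\E[\bar X\bar S_2^2]$, $\cov(R_X,S_2)$ and $\cov(X,S_4)$ is $O(w^{3/2}(N\chi)^2\E X)$. Within a level, $m^2\E X$ grows at rate $4+k_X+O(s^{-1/3})$. So \eqref{eq:gen} and \eqref{eq:L} give
\[
\dot c_X=-2c_X+k_Xc_{S_2}+g_X+O(s^{-1/3}).
\]
Solving first for $X=S_2$, and then for the other two, gives the last row up to $O(s^{-1/14})$.

By \eqref{eq:L} again, $\frac d{ds}\log(\E X/N)=k_X+w(k_Xc_X-r_X)$. For $S_2,S_3,F$ this equals $1-w$, $3-9w$ and $2-\frac{17}4w$ respectively, up to $O(s^{-15/14})$. Therefore
\[
\dot u/u=-6w+O(s^{-15/14}),\qquad\dot b/b=-\tfrac94w+O(s^{-15/14}).
\]
The errors are integrable, so $bu^{-3/8}$ has a finite positive limit.

Since $w=u^2\chi^3/N$, we also have
\[
\frac d{ds}u^{-2}=(12+o(1))\frac{\chi^3}N=\frac{4+o(1)}N\,\frac d{ds}\chi^3 .
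\]
By \eqref{eq:loc}, the increment of $u^{-2}$ over level $j$ tends to the positive constant $4c_0^{-3}(1-L^{-d})$. Both claims follow.
\end{proof}

\subsection{Sizes and diameters of the blobs}
From now on the blobs are the clusters of $\kappa_{h_{n+1}}$ on $\Lambda_n$, and $N=V$. With the parameters \eqref{eq:param},
\[
\delta=w^{1/3}\asymp n^{-1/3},\qquad m\asymp n^{-1/2}V^{2/3},\qquad\ell\asymp n^{-3/16}V^{1/3}.
\]
Put $M_1=n^{-6}V^{2/3}$, $M_2=n^{-30}V^{2/3}$ and $\rho=\lceil n^{-2}V^{1/3}\rceil$. A blob is \emph{small} if its size is at most $M_1$, and \emph{large} otherwise. It is \emph{dust} if its size is at most $M_2$. By Theorem~\ref{thm:H}(a), for some $D_0\asymp n^{1/4}$ with $D_0\ge1$,
\begin{equation}\label{eq:tail}
\pr(|K|\ge k)\le D_0k^{-1/2}\quad\text{for all }k>0.
\end{equation}

\begin{lem}\label{lem:diam}
Whp every small blob has diameter less than $\rho$, and every blob has size at most $n^{1/40}m$ and diameter at most $n^{1/40}\ell$.
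\end{lem}

\begin{proof}
The first two paragraphs adapt arguments of Kozma and Nachmias \cite{KN} and of Nachmias and Peres \cite{NP}. Let $\pi(r)$ be the supremum of the probability that some vertex is at graph distance exactly $r$ from $x$. The supremum is over $x$ and over all deletions of a deterministic set of possible edges. The bound \eqref{eq:tail} survives such deletions. Given a breadth-first exploration up to a generation with $k$ vertices, the chance of surviving $r$ more generations is at most $k\pi(r)$.

If $|K_x|<\eps r^2$, then some generation in $[r,2r)$ has fewer than $\eps r$ vertices. Stopping at the first one gives
\[
\pi(3r)\le\frac{D_0}{\sqrt\eps\,r}+\eps r\,\pi(r)^2 .
\]
Take $D_1=216D_0^2$ and $\eps=1/(6D_1)$. Induction gives $\pi(3^j)\le D_13^{-j}$, and hence $\pi(r)\le3D_1/r$ for all $r$. Now suppose that generation $\rho$ from $x$ is nonempty and that the ball of radius $\rho$ has at most $M_1$ vertices. Then at least half of the generations $1,\dots,\rho$ are \emph{thin}, meaning that they have at most $2M_1/\rho$ vertices. Let $r=\lceil12D_1M_1/\rho\rceil$. Starting from the first thin generation, repeatedly move to the first thin generation at least $r$ later. At least $\rho/(2r)-1$ moves succeed, and each has conditional probability at most $1/2$. Since $\rho/r\gtrsim n^{3/2}$, a union bound over the $V=L^{nd}$ vertices shows that whp no such $x$ exists. This proves the claim on small blobs.

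On the same event, a blob of diameter at least $R=n^{1/40}\ell$ contains two balls of radius $\rho$, each with more than $M_1$ vertices, at distance at least $R/2$. Then $X_{0,k}\ge M_1^2(R/2)^k$. By Lemma~\ref{lem:mom}, this has probability $O(n^{12-k/40})$, which tends to zero for large $k$. The size bound follows from $\E S_p\lesssim nm^p$ with $p$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
On $\Lambda_n\setminus\{0\}$, the difference $\beta_cJ_n^\per-\kappa_{h_{n+1}}$ is a constant $t_0$, and
\[
Vt_0=Vh_{n+1}+\beta_c\sum_{x\notin\Lambda_n}J(x)=T_n .
\]
So the graph $G$ of the theorem arises from the blobs by adding a Poisson$(t)$ number of edges to each pair, where $t=t_0+\lambda u_n^{2/3}V^{-4/3}\asymp V^{-4/3}$. Since $1/n=o(u^{2/3})$, \eqref{eq:t} follows from \eqref{eq:loc} and Proposition~\ref{prop:logs}.

Let $\theta_1$ and $\theta_2$ be the sums of $t|B|^2$ over small blobs and over dust respectively. Let $Z$ be the total size of the large blobs. By \eqref{eq:tail}, $\E\theta_i\lesssim tVD_0\sqrt{M_i}$. Also $Z\le S_2/M_1$. So whp
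\begin{equation}\label{eq:theta}
\theta_1\le1/n,\qquad\theta_2\le n^{-14},\qquad Z\lesssim n^6V^{2/3}.
\end{equation}

\emph{Step 1: removing the dust.} Let $G'$ be the subgraph of $G$ induced by the blobs that are not dust. Whp, removing the dust changes $S_2$, $S_3$ and $F$ by at most $\theta_2/t$, $M_2\theta_2/t$ and $\rho\theta_2/t$. These are relative changes of order at most $n^{-14}$. Together with Lemma~\ref{lem:conc} and $\sqrt w=\delta^{3/2}$, this gives hypothesis (i) of Lemma~\ref{lem:blob} for the remaining blobs. Hypothesis (ii) follows from Lemma~\ref{lem:diam} and $aM_2\gtrsim n^{-31}$. Hence the components of $G'$ satisfy \eqref{eq:main}.

\emph{Step 2: restoring the dust.} Condition on blobs satisfying \eqref{eq:theta} and Lemma~\ref{lem:diam}. Consider the multigraph whose vertices are the blobs and whose edges are the new edges between distinct blobs. Counting paths gives the following bounds on conditional expectations.
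\begin{itemize}
\item Paths from a large blob to a large blob, possibly the same one, whose interior blobs are small and include dust: at most $tZ^2\sum_{k\ge1}k\theta_2\theta_1^{k-1}=O(n^{-2})$.
\item Cycles of small blobs that include dust: at most $\sum_{k\ge2}\theta_2\theta_1^{k-1}=o(1)$.
\item Paths of $n$ small blobs: at most $tV^2\theta_1^{n-2}=o(1)$.
\item The total size of the blobs reached from a large blob by a path of small blobs that includes dust: at most $Z\sum_{k\ge1}k\theta_2\theta_1^{k-1}=o(V^{2/3})$.
\item The sum of the squared sizes of the components, of $G$ or of $G'$, that contain no large blob: at most $t^{-1}\sum_{k\ge1}\theta_1^k=o(V^{4/3})$.
\end{itemize}
By the first two bounds, whp no dust blob lies on a cycle or on a path between large blobs.

Let $\cC'$ be a component of $G'$ containing a large blob, and let $\cC\supseteq\cC'$ be its component in $G$. Every edge leaving $\cC'$ is a bridge, so the inclusion is isometric. The set $\cC\setminus\cC'$ consists of small blobs. By the third bound, it lies within distance $n\rho=o(V^{1/3})$ of $\cC'$. By the fourth, it has $o_P(V^{2/3})$ vertices. So the rescaled spaces $\cC$ and $\cC'$ are at Gromov--Hausdorff--Prokhorov distance $o_P(1)$, uniformly in $\cC'$.

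The map $\cC'\mapsto\cC$ is a bijection between the components of $G'$ and of $G$ that contain a large blob. By the fifth bound, all other components have rescaled mass $o_P(1)$. The limiting masses are positive and distinct, so whp the bijection preserves any fixed number of leading ranks. Thus $G$ has the same scaling limit as $G'$. \qed

\subsection{Proof of Proposition~\ref{prop:D}}\label{sec:D}
Put $M=V^{\alpha/(2d)}$. By Theorem~\ref{thm:H}(b), the kernel $\kappa_{h_{n+1}}\le\beta_cJ_n^\per$ has $\E S_p\asymp M^p$ for $p\ge2$. By Lemma~\ref{lem:var}, $\E S_3^2\lesssim M^6$. Hence
\[
M^3\lesssim\E S_3\lesssim\eps M^3+M^3\,\pr(|\cC_1|>\eps M)^{1/2}.
\]
So $\pr(|\cC_1|>\eps M)$ is bounded below for some $\eps>0$. The convergence in the proposition would therefore force $c_nM\lesssim1$.

Explore a cluster of the periodic model and lift it to $\bH$, one vertex at a time, as in \cite{BS}. This shows that its size is stochastically at most $|K^\infty|$. The expected number of components of size at least $yM$ is thus at most $V\pr(|K^\infty|\ge yM)/(yM)\lesssim y^{-2d/\alpha}$. Since $2d/\alpha<3/2$, the expectation of $\sum_i\min\{c_n|\cC_i|,1\}^{3/2}$ is bounded. Fatou's lemma gives $\sum_i\gamma_i(\lambda)^{3/2}<\infty$ almost surely. This is impossible, because $y^{3/2}\#\{i:\gamma_i(\lambda)\ge y\}$ converges in probability to a positive constant as $y\downarrow0$ \cite{JS}. \qed

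\end{document}
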